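\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[text={6.5in,9.0in},centering]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Cov}{Cov}

\title{Ergodicity of the infinite hard-disk gas from Galilean shear}
\author{Claude}
\date{Autonomous unpublished manuscript}

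\begin{document}
\maketitle

\begin{abstract}
We consider the Newtonian motion of infinitely many particles in thermal
equilibrium. Combining a Gaussian representation of covariances with the
decorrelating effect of Galilean shears, we prove that the flow $\Phi_t$ of the
hard-disk gas in the plane is ergodic, in every pure phase and at every
activity. It is in fact weakly mixing: for all square-integrable $f$ and $g$,
\[
  \frac1T\int_0^T\big|\Cov[g,f\circ\Phi_t]\big|\,\ud t\longrightarrow0,
  \qquad T\to\infty.
\]
The same holds for a large class of finite-range pair potentials, including
Lennard-Jones potentials with a smooth cutoff. On the line we prove mixing, with
covariances of order at most $t^{-1/2+\varepsilon}$ for smooth local observables
whose static correlations are integrable. As far as we know, ergodicity of a
homogeneous infinite gas of interacting particles at rest was previously known
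only in explicitly solvable cases.
\end{abstract}

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}\label{S:intro}

This paper concerns the motion of infinitely many particles of unit mass in
$\R^d$. A configuration is a collection $\omega=\{(q_i,p_i)\}$ of positions and
velocities, with finitely many positions in each bounded set. In the
\textit{hard-sphere model} (H), the particles are balls of diameter one that move
freely between elastic collisions:
\begin{equation}\label{E:hard}
  \dot q_i=p_i,\qquad
  p_i\mapsto p_i-\big((p_i-p_j)\cdot(q_i-q_j)\big)(q_i-q_j)
  \quad\text{when }|q_i-q_j|=1.
\end{equation}
In the \textit{potential model} (V), they obey Newton's equations
\begin{equation}\label{E:newton}
  \dot q_i=p_i,\qquad \dot p_i=-\sum_{j\ne i}\nabla V(q_i-q_j).
\end{equation}
The potential $V$ is even, bounded below, superstable in the sense of
\cite{Ruelle}, and zero on $\{|a|\ge1\}$. It is $C^1$, except that it may
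diverge at the origin, and for some constant $C_V$,
\begin{equation}\label{E:V}
  |\nabla V(a)-\nabla V(b)|\le\big(\Lambda(a)+\Lambda(b)\big)\min(|a-b|,1),
  \qquad \Lambda(a)\coloneqq C_V(1+|V(a)|)^{3/2}\mathbf 1_{|a|<1}.
\end{equation}
Examples are the nonnegative $C^2$ potentials of range one with $V(0)>0$ and, for
$d\le3$, the Lennard-Jones potential with a smooth cutoff.

Fix an inverse temperature $\beta>0$ and an activity $z>0$. Under an
\textit{equilibrium state} $\mu$, the positions form a translation-invariant
Gibbs point process with these parameters. Given the positions, the velocities
are independent centered Gaussian vectors with covariance $\beta^{-1}I$. We also
require that the number $N_R$ of particles in the ball $B_R=\{|x|<R\}$ satisfy
\begin{equation}\label{E:ruelle}
  \mu(N_R\ge n)\le e^{-cn^2/R^d},\qquad R\ge1,\quad n\ge C_0R^d,
\end{equation}
for some $c,C_0>0$. This is automatic for (H). For (V), Ruelle proved it for
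every tempered Gibbs state \cite[Sections~2 and~5]{Ruelle}. We call $\mu$
\textit{spatially ergodic} if it is ergodic under the translations $\tau_x$,
which add $x\in\R^d$ to every position.

A \textit{solution} is a family of trajectories that obey the equations of
motion, only finitely many of which meet any bounded space--time region. For (H)
it is understood that each particle has finitely many collisions in bounded time
intervals, that no particle touches two others at once, and that velocities are
right-continuous. An \textit{equilibrium flow} is a jointly measurable group
$(\Phi_t)_{t\in\R}$ of $\mu$-preserving maps, almost every orbit of which is a
solution. Alexander \cite{Alexander} constructed such a flow for every Gibbs
state of hard spheres. Constructions for smooth and singular potentials are
given in \cite{Lanford,MPP,PPT}. Our results apply to any equilibrium flow.

Whether these flows are ergodic is the infinite-volume form of Boltzmann's
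ergodic problem; see the surveys \cite{DSS,Szasz}. The known cases depend on an
explicit description of the motion. Volkovysskii--Sinai \cite{VS} treated the
ideal gas, Sinai \cite{SinaiRods} and Aizenman--Goldstein--Lebowitz \cite{AGL}
treated identical hard rods, and Lanford--Lebowitz \cite{LL} treated harmonic
crystals. There are also results for an ideal gas coupled to one distinguished
particle \cite{BPPSS}. The hyperbolic theory of finitely many disks on a torus
\cite{Simanyi} provides no estimates that pass to infinite volume. For general
interactions, the theorem of Pugh--Shub \cite{PS} gives ergodicity as seen by an
observer moving with \emph{almost every} velocity, and related results for
quantum systems appear in \cite{Doyon,AD}. These say nothing about a prescribed
velocity, and a frozen structure in the gas would show up exactly at velocity
zero. Our main result settles the problem in the plane.

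\begin{theorem}[Ergodicity in the plane]\label{thm:plane}
Let $d=2$, and let $\Phi$ be an equilibrium flow for \textup{(H)} or
\textup{(V)}, with arbitrary $\beta,z>0$. If $F\in L^2(\mu)$ and $\lambda\in\R$
satisfy $F\circ\Phi_t=e^{i\lambda t}F$ for all $t$, then $F$ is translation
invariant. In particular, if $\mu$ is spatially ergodic, then $\Phi$ is ergodic
and weakly mixing:
\begin{equation}\label{E:weak-mixing}
  \lim_{T\to\infty}\frac1T\int_0^T\big|\Cov[g,f\circ\Phi_t]\big|\,\ud t=0,
  \qquad f,g\in L^2(\mu).
\end{equation}
\end{theorem}

Every Gibbs state of hard disks is translation invariant \cite{Richthammer}, so
every extremal one is spatially ergodic. Theorem~\ref{thm:plane} therefore covers
all pure phases of hard disks, however dense. In each of them, time averages
converge almost surely to ensemble averages.

We take our approach from the work of Chen--Jim\'enez \cite{CJ} on the KPZ
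equation. They represent a covariance by Gaussian calculus, and they evaluate its
limit by showing that the space--time shear $(t,x)\mapsto(t,x+vt)$ is a source of
decorrelation \cite[Lemma~4.3]{CJ}. Both ingredients have counterparts for a gas.
The Maxwellian velocities supply the Gaussian structure. Galilean invariance
supplies the shear, which displaces an observable at time $t$ by $vt$ and so
decorrelates it from an observable at time zero.

\begin{remark}[Method and main obstacles]\label{R:method}
White noise is invariant under shears, but an equilibrium state is not. It only
tolerates a boost of size $R^{-d/2}$ inside $B_R$.We first show that influence from outside $B_R$ needs a time of order at least
$R/\log R$ to reach the center. Until then, the local boost acts there as a
shear, and the Cameron--Martin formula relates the sheared covariance to the
original one. The displacement obtained in this way is $R^{1-d/2}/\log R$. On the
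line it diverges, and mixing follows.

In the plane the displacement tends to zero, so no single scale is enough. We
differentiate in the shear parameter and use that the momentum of a large region
is nearly conserved. An eigenfunction that is not translation invariant then
forces local observables to carry spectral weight in every dyadic frequency band
near its eigenvalue. The sum of these weights would be infinite.
\end{remark}

The summation over scales is a dynamical version of the Mermin--Wagner argument
\cite{Mermin,FP,Richthammer}. The corresponding fluctuations have been observed
in two-dimensional glasses \cite{Illing}. Boosts were used to pass from spatial
to temporal clustering in quantum field theory in \cite{NT,JNW}. Our propagation
estimate builds on the use of stationarity and clusters in
\cite{SinaiCluster,Lanford,Alexander}, and light cones with logarithmic
corrections are known for oscillator lattices \cite{MPPT,BCDM}. For hard disks,
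we need the correction to be essentially no larger than one power of the
logarithm.

The same ideas give two further results. Smooth observables are defined in
Section~\ref{SS:observables}.

\begin{theorem}[Mixing on the line]\label{thm:line}
Let $d=1$ and let $\mu$ be spatially ergodic. Then every equilibrium flow is
mixing. If $f$ and $g$ are smooth observables for which $\Cov[f,f\circ\tau_x]$
and $\Cov[g,g\circ\tau_x]$ are integrable in $x$, then for every $\varepsilon>0$,
\begin{equation}\label{E:rate}
  \Cov[g,f\circ\Phi_t]=O\big(t^{-1/2+\varepsilon}\big),\qquad t\to\infty.
\end{equation}
\end{theorem}

A gas with mean velocity $v$ is obtained from $\mu$ by a boost, and its flow is
conjugate to $(\tau_{tv}\Phi_t)_{t\in\R}$ acting on $\mu$.

\begin{theorem}[Mixing for a moving gas]\label{thm:moving}
Let $d\ge2$. Suppose that the interaction and $\mu$ are rotation invariant, and
that $\mu$ is spatially ergodic. For every $v\ne0$, the flow $(\tau_{tv}\Phi_t)$
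has absolutely continuous spectrum on the functions of mean zero, and hence is
mixing.
\end{theorem}

We do not prove mixing for the planar gas at rest, or ergodicity at rest for
$d\ge3$. One expects Theorem~\ref{thm:plane} to fail for $d=3$, since a crystal
averaged over translations should be spatially ergodic without being ergodic in
time. We also do not classify the stationary states, which is the different
property needed to derive the Euler equations \cite{OVY}.

\paragraph{Organization of the paper.} Section~\ref{S:representation} derives the
Gaussian representation of sheared covariances and the near conservation of
momentum. Both rest on a propagation estimate, which is proved in
Section~\ref{S:propagation}. Section~\ref{S:shear} shows that shears decorrelate
and proves Theorem~\ref{thm:moving}. Section~\ref{S:decay} proves
Theorem~\ref{thm:line}. It then proves Theorem~\ref{thm:plane} by (i) reducing to
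a frequency band and (ii) summing over bands.

\section{Gaussian representation and basic bounds}\label{S:representation}

We write $\E$ for expectation under $\mu$, $\Norm{\cdot}_k$ for the norm of
$L^k(\mu)$, and $\rho$ for the particle density. The operators
$U_tf\coloneqq f\circ\Phi_t$ form a strongly continuous unitary group on
$L^2(\mu)$. Constants $c,C>0$ may depend on the model, on $\mu$ and on the
observables, but not on $R$, $t$ or the shear parameter. The radius $R$ is always
taken sufficiently large.

\subsection{Observables and finite propagation}\label{SS:observables}

Let $\theta_v$ be the boost that adds $v$ to every velocity. Let $O$ be the
identity or, if the interaction is rotation invariant, any rotation acting on
positions and velocities. The Galilean transformation
\begin{equation}\label{E:galilei}
  G_t\coloneqq\tau_{x+tv}\,\theta_v\,O
\end{equation}
maps each solution $(\omega_t)$ to a solution $(G_t\omega_t)$.

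Two configurations are \textit{$R$-close} if there is a one-to-one pairing between
some of their particles with two properties. Every particle of either
configuration located in $B_{R/2}$ is paired, and paired particles differ by at
most $R^{-40}$ in position and in velocity.

\begin{proposition}[Finite propagation]\label{P:propagation}
There are $c_0>0$ and events $\Omega_R$ with $\mu(\Omega_R^c)\le R^{-40}$ for
which the following holds. Let $G_t$ be as in \eqref{E:galilei} with
$|x|,|v|\le1$. If $\omega,\omega'\in\Omega_R$ and $\omega'$ agrees with
$G_0\omega$ in $B_R$, then $\Phi_t\omega'$ and $G_t\Phi_t\omega$ are $R$-close
whenever
\begin{equation}\label{E:cone}
  0\le t\le c_0R/\log R.
\end{equation}
\end{proposition}

The proof is given in Section~\ref{S:propagation}. Take $\omega'=\tau_x\omega$
and let $R\to\infty$ along the integers. The Borel--Cantelli lemma gives
\begin{equation}\label{E:commute}
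  \Phi_t\tau_x=\tau_x\Phi_t\quad\text{almost surely},
\end{equation}
first for $|x|\le1$ and $t\ge0$, and then for all $x,t$ by the group property. In
the same way, $\Phi_t$ commutes with rotations under the hypotheses of
Theorem~\ref{thm:moving}.

A \textit{smooth observable} is a real function of the form
\[
  f(\omega)=\Psi\Big(\sum_i\varphi_1(q_i,p_i),\dots,\sum_i\varphi_n(q_i,p_i)\Big),
\]
where $\varphi_l\in C_c^\infty(\R^{2d})$, and $\Psi$ is smooth and bounded with
bounded derivatives. These functions span a dense subspace of $L^2(\mu)$. Fix a
unit vector $\be$ and set
$Df\coloneqq\frac{\ud}{\ud s}f\circ\tau_{s\be}\big|_{s=0}$. Taylor's formula and
\eqref{E:ruelle} give, for $|s|,|\nu|\le1$ and all $y\in\R^d$,
\begin{equation}\label{E:taylor}
  \Norm{f\circ\tau_y\theta_{\nu\be}-f\circ\tau_y}_2\le C|\nu|,\qquad
  \Norm{f\circ\tau_{s\be}-f-sDf}_2\le Cs^2.
\end{equation}

Choose a smooth $\chi\ge0$ supported in $[-1,1]^d$ with
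$\sum_{a\in\Z^d}\chi(\cdot-a)=1$, and define the local momenta
\[
  \pi_a\coloneqq\sum_i\chi(q_i-a)\,p_i\cdot\be,\qquad a\in\Z^d.
\]
If $f$ is a smooth observable or $f=\pi_0$, there is $r=r(f)$ such that any two
$R$-close configurations $\eta,\eta'$ satisfy
\begin{equation}\label{E:lipschitz}
  |f(\eta)-f(\eta')|\le CR^{-40}H(\eta),\qquad
  H(\eta)\coloneqq\sum_{(q,p)\in\eta,\ |q|<r}(1+|p|).
\end{equation}
By \eqref{E:ruelle}, $H$ and $\pi_0$ have moments of all orders.

\subsection{Representation of sheared covariances}

Fix a Lipschitz function $w:\R^d\to[0,1]$ that equals one on $B_2$ and vanishes
outside $B_3$. Then $\phi_R\coloneqq\sum_aw(a/R)\chi(\cdot-a)$ equals one on $B_R$
and vanishes outside $B_{4R}$. Define
\begin{gather}
  P=P_R\coloneqq\sum_i\phi_R(q_i)\,p_i\cdot\be=\sum_aw(a/R)\,\pi_a,\qquad
  Q\coloneqq\sum_i\phi_R(q_i)^2,\label{E:P}\\
  \calE_\nu\coloneqq\exp\Big(\beta\nu P-\tfrac12\beta\nu^2Q\Big),\qquad\nu\in\R.
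  \label{E:density}
\end{gather}
Suppose that $\omega$ has law $\mu$, and add $\nu\phi_R(q_i)\be$ to each velocity
$p_i$. By the Cameron--Martin formula, applied conditionally on the positions,
the new configuration has law $\calE_\nu\,\ud\mu$.

\begin{lemma}[Gaussian bounds]\label{L:gaussian}
For $|\nu|\le R^{-d/2}$ and every integer $m\ge1$,
\begin{gather}
  \Norm{\calE_\nu}_2\le C,\qquad
  \Norm{\calE_\nu-1-\beta\nu P}_2\le C\nu^2R^d,\label{E:density-bounds}\\
  \Big\|\sum_{l=0}^m(-1)^l\binom ml\calE_{l\nu}\Big\|_2\le C_m(\nu^2R^d)^{m/2}.
  \label{E:differences}
\end{gather}
Moreover, $\Norm P_2\le CR^{d/2}$, and for $M\ge1$,
\begin{equation}\label{E:P-tail}
  \E\big[|P|\,\mathbf 1_{|P|>MR^{d/2}}\big]\le CR^{d/2}\big(e^{-cM^2}+e^{-cR^d}\big).
\end{equation}
\end{lemma}

\begin{proof}
Given the positions, $P$ is centered Gaussian with variance $Q/\beta$. Since
$Q\le N_{4R}$, each exponential moment of $Q/R^d$ is bounded uniformly in $R$, by
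\eqref{E:ruelle}. In particular, $\Norm P_2\le CR^{d/2}$.

Put $y=\beta\nu^2Q$. In the conditional Hermite expansion of $\calE_\nu$, the term
of degree $n$ is homogeneous of degree $n$ in $\nu$ and has conditional second
moment $y^n/n!$. The two variables in \eqref{E:density-bounds} thus have
conditional second moments $e^y$ and $e^y-1-y$. The difference in
\eqref{E:differences} removes the terms with $n<m$ and multiplies the others by a
factor of size at most $2^mm^n$. Its conditional second moment is therefore at
most $4^m(m^2y)^me^{m^2y}$. Taking expectations proves both displays.

For \eqref{E:P-tail}, use the conditional Gaussian tail on
$\{Q\le C_0(4R)^d\}$. On the complement, use Cauchy--Schwarz and
\eqref{E:ruelle}.
\end{proof}

\begin{proposition}[Shear identity]\label{P:identity}
Let $g$ be a smooth observable, and let $f$ be a smooth observable or $\pi_0$. If
$|\nu|\le R^{-d/2}$ and \eqref{E:cone} holds, then
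\begin{equation}\label{E:identity}
  \E\big[(g\circ\theta_{\nu\be})\,U_t(f\circ\tau_{\nu t\be}\theta_{\nu\be})\big]
  =\E[\calE_\nu\,g\,U_tf]+O(R^{-10}).
\end{equation}
\end{proposition}

\begin{proof}
Obtain $\omega'$ from $\omega$ by adding $\nu\phi_R(q_i)\be$ to each $p_i$, and set
\[
  X=g(\theta_{\nu\be}\omega)\,f(\tau_{\nu t\be}\theta_{\nu\be}\Phi_t\omega),\qquad
  X'=g(\omega')\,f(\Phi_t\omega').
\]
The two expectations in \eqref{E:identity} are $\E X$ and $\E X'$. The invariance
of $\mu$ under $\Phi_t$ and translations gives $\Norm X_2\le C$, and
$\Norm{X'}_2^2\le C\Norm{\calE_\nu}_2\Norm f_4^2\le C$.

The event that $\omega$ or $\omega'$ lies outside $\Omega_R$ has probability at
most $R^{-40}+\Norm{\calE_\nu}_2R^{-20}$. By Cauchy--Schwarz, it contributes
$O(R^{-10})$ to $\E|X-X'|$. Since $\omega'$ agrees with $\theta_{\nu\be}\omega$ in
$B_R$, the two factors involving $g$ are equal. Hence, by
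Proposition~\ref{P:propagation} and \eqref{E:lipschitz}, the complementary event
contributes $O(R^{-40})$.
\end{proof}

\begin{corollary}[Infinitesimal shear]\label{C:infinitesimal}
Let $d=2$ and assume \eqref{E:cone}. For smooth observables $f$ and $g$,
\begin{equation}\label{E:ward}
  \beta\,\E[P\,g\,U_tf]=t\,\E[g\,U_tDf]+O(1).
\end{equation}
In addition,
\begin{equation}\label{E:ward-momentum}
  \beta\,\E[P\,U_t\pi_0]=\rho+O(R^{-2}).
\end{equation}
\end{corollary}

\begin{proof}
Take $\nu=R^{-4}$. By \eqref{E:density-bounds}, the right side of
\eqref{E:identity} equals
\[
  \E[g\,U_tf]+\beta\nu\,\E[P\,g\,U_tf]+O(\nu R^{-2}).
\]
For smooth $f$, \eqref{E:taylor} shows that the left side equals
$\E[g\,U_tf]+\nu t\,\E[g\,U_tDf]+O(\nu+\nu^2t^2)$. This gives \eqref{E:ward}. For
$g=1$ and $f=\pi_0$, the left side equals $\rho\nu$, because $\int\chi=1$. Since
$\E\pi_0=0$, we obtain \eqref{E:ward-momentum}.
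\end{proof}

\subsection{Near conservation of momentum}

In the plane $P_R$ has size $R$, but it changes by only $O(1)$ in unit time.

\begin{lemma}[Momentum increments]\label{L:momentum}
If $d=2$, then $\Norm{U_tP_R-P_R}_2\le C$ for all $t\in[0,1]$.
\end{lemma}

\begin{proof}
Set $\Gamma_t(a)=\E[\pi_a\,U_t\pi_0]$. By \eqref{E:commute},
$\E[\pi_a\,U_t\pi_b]=\Gamma_t(a-b)$.

Let $\omega^a$ be $\omega$ with the velocities of all particles in $a+[-1,1]^2$
reversed. This operation preserves $\mu$ and changes the sign of $\pi_a$, so
\[
  \Gamma_t(a)=\tfrac12\,\E\Big[\pi_a(\omega)\big(\pi_0(\Phi_t\omega)-\pi_0(\Phi_t\omega^a)\big)\Big].
\]
For large $|a|$, the configurations $\omega$ and $\omega^a$ agree in $B_{|a|/2}$.
Apply Proposition~\ref{P:propagation} with radius $|a|/2$, then
\eqref{E:lipschitz} and H\"older's inequality. This gives
\begin{equation}\label{E:Gamma-decay}
  |\Gamma_t(a)|\le C(1+|a|)^{-20},\qquad t\in[0,1].
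\end{equation}
Letting $R\to\infty$ in \eqref{E:ward-momentum}, we find
$\sum_a\Gamma_t(a)=\rho/\beta$ for every $t\in[0,1]$. Thus
$\Delta\coloneqq\Gamma_0-\Gamma_t$ has sum zero. With $w_a=w(a/R)$, it follows that
\[
  \Norm{U_tP-P}_2^2=2\sum_{a,b}w_aw_b\,\Delta(a-b)
  =-\sum_{a,b}(w_a-w_b)^2\,\Delta(a-b).
\]
For fixed $n=a-b$, at most $CR^2$ terms are nonzero, and each has
$(w_a-w_b)^2\le C|n|^2R^{-2}$. The sum is therefore bounded by
$C\sum_n|n|^2|\Delta(n)|$, which is at most $C$ by \eqref{E:Gamma-decay}.
\end{proof}

\section{Propagation bounds}\label{S:propagation}

We prove Proposition~\ref{P:propagation} separately for the two models. In both
cases $k=\lceil C_1\log R\rceil$ for a large constant $C_1$, and ``the two
solutions'' are $(\Phi_t\omega')$ and $(G_t\Phi_t\omega)$. For $0\le t\le R$, a
particle of $G_t\Phi_t\omega$ in $B_{2R}$ corresponds to a particle of
$\Phi_t\omega$ in $B_{4R}$. The transformation preserves distances between
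particles and changes each speed by at most one.

We use the Gibbs property through the formula \cite{NZ} for the correlation
functions, that is, the densities of the factorial moment measures:
\begin{equation}\label{E:gnz}
  \rho_n(x_1,\dots,x_n)=z^n\,\E\exp\Big(-\beta\sum_{l<m}V(x_l-x_m)
  -\beta\sum_{l}\sum_iV(x_l-q_i)\Big).
\end{equation}
For (H), $V$ is $+\infty$ on $B_1$ and zero elsewhere. In that case
$\rho_n\le z^n$, and $\rho_n$ vanishes on overlapping configurations.

\subsection{Hard spheres}

\begin{proof}[Proof of Proposition~\ref{P:propagation} for \textup{(H)}]
A \textit{chain} with $n\ge0$ links is a sequence $\mathbf i=(i_0,\dots,i_n)$ of
distinct particles. Its \textit{root} is $i_0$. Its \textit{slack} and
\textit{total speed} are
\[
  s(\mathbf i)=\sum_{m=1}^n\big(|q_{i_m}-q_{i_{m-1}}|-1\big),\qquad
  u(\mathbf i)=\sum_{m=0}^n|p_{i_m}|.
\]

\paragraph{Step I: static bounds.} Choose $b\ge1$ with
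$z\int_{|y|\ge1}e^{-b(|y|-1)}\,\ud y\le e^{-2}$. By \eqref{E:gnz}, the sum over
chains with $n$ links rooted in $B_{4R}$ satisfies
\begin{equation}\label{E:chain-sum}
  \E\sum_{\mathbf i}e^{-bs(\mathbf i)}\le CR^de^{-2n}.
\end{equation}
Call a chain \textit{tight} if it has exactly $k$ links and slack at most $k/b$. By
\eqref{E:chain-sum}, a tight chain rooted in $B_{4R}$ exists with probability at
most $CR^de^{-k}$.

Let $m_1$ be the Maxwellian mean of $e^{|p|}$, put $A_0=1+2\log m_1$, and define
\[
  M(\omega)=\sup_{\mathbf i}\big(u(\mathbf i)-bs(\mathbf i)-A_0k\big)_+.
\]
The supremum is over chains with at most $k$ links rooted in $B_{4R}$, and it is
zero if there are none. Using $y_+\le e^y$ and \eqref{E:chain-sum}, we get
$\E M\le CR^dm_1^{k+1}e^{-A_0k}\le CR^de^{-k}$.

\paragraph{Step II: the good event.} Set $A=A_0+2$ and $\delta=1/(32bA)$. Let
$\Omega_R$ consist of those $\omega$ whose orbit is a solution, satisfies
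$\int_0^RM(\Phi_t\omega)\,\ud t\le1$, and has no tight chain rooted in $B_{4R}$ at
any time in $\delta\Z\cap[0,R]$. Stationarity and Markov's inequality give
$\mu(\Omega_R^c)\le CR^{d+1}e^{-k}\le R^{-40}$ if $C_1$ is large.

Let $\omega,\omega'\in\Omega_R$. In each of the two solutions, at every time
$t\in[0,R]$, all chains with at most $k$ links rooted in $B_{2R}$ satisfy
\begin{equation}\label{E:speed}
  u(\mathbf i)\le bs(\mathbf i)+Ak+M(t),
\end{equation}
for a function $M(t)\ge0$ with $\int_0^RM(t)\,\ud t\le1$.

Fix a time step $J=[t_0,t_0+\delta]\subset[0,R]$ with $t_0\in\delta\Z$. By
\eqref{E:speed} for chains without links, each particle travels a distance at most
$\delta Ak+1\le k$ inside $B_{2R}$ during $J$.

\paragraph{Step III: contact chains are short.} Suppose that the two solutions
agree in $B_r$ at time $t_0$, where $r\le R$. Call the particles that lie in $B_r$
at that time \textit{shared}. They stay in $B_{2R}$ during $J$. A \textit{contact
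chain} is a chain of shared particles in which any two consecutive members touch
during $J$ in at least one of the two solutions.

Consider a contact chain with at most $k$ links, and let $s_0$ be its slack at time
$t_0$. Let $\ell$ and $\ell'$ be the total distances traveled by its members
during $J$ in the two solutions. In the first solution the slack stays below
$s_0+2\ell$, so \eqref{E:speed} gives $\ell\le\delta(bs_0+2b\ell+Ak)+1$. The same
applies to $\ell'$. Hence
\[
  \ell,\ \ell'\le2\delta(bs_0+Ak)+2.
\]
Each link closes in one of the solutions, and each particle belongs to at most two
links. Therefore
\[
  s_0\le2(\ell+\ell')\le8\delta(bs_0+Ak)+8\le\frac{s_0}4+\frac k{4b}+8,
\]
so $s_0\le k/b$ for large $R$. There is no tight chain at time $t_0$, so no contact
chain has exactly $k$ links. By truncation, none has more. It follows that the two
ends of any contact chain are within distance $k+k/b\le2k$ at time $t_0$.

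\paragraph{Step IV: spread of disagreement.} For a shared particle $i$, let
$\sigma_i$ be the first time after $t_0$ at which its two velocities differ.
Velocities are piecewise constant and right-continuous, so $\sigma_i>t_0$.

Suppose that $\sigma_i\in J$. At time $\sigma_i$, particle $i$ collides with some
particle $j$ in at least one solution. We claim that either $j$ is not shared or
$\sigma_j<\sigma_i$. Otherwise, $i$ and $j$ would have the same positions and
incoming velocities in both solutions. Since collisions are binary, the outgoing
velocities of $i$ would then agree, contrary to the definition of $\sigma_i$.

Repeating this argument, we obtain a contact chain rooted at $i$ whose last member
touches a particle that is not shared. The members are distinct because the times
$\sigma$ decrease strictly, and the construction stops because only finitely many
particles are shared.

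Now suppose that $i$ starts in $B_{r-5k}$. By Step~III the last member starts in
$B_{r-3k}$, so it stays in $B_{r-2k}$. Particles that are not shared stay outside
$B_{r-k}$, so the final contact is impossible. Thus every particle starting in
$B_{r-5k}$ has the same trajectory in both solutions during $J$. Consequently the
solutions agree in $B_{r-6k}$ throughout $J$.

By induction over the time steps, they agree at time $t$ in the ball of radius
$R-6k(1+t/\delta)$. If $c_0$ is small, this radius is at least $R/2$ under
\eqref{E:cone}.
\end{proof}

\subsection{Pair potentials}

\begin{proof}[Proof of Proposition~\ref{P:propagation} for \textup{(V)}]
With empty maxima equal to zero, define
\[
  W=\max_{q_i\in B_{4R}}|p_i|,\qquad
  L=\max_{q_i\in B_{4R}}\sum_{j\ne i}\Lambda(q_i-q_j),\qquad
  M=(W-k)_++(L-k^2)_+.
\]

\paragraph{Step I: the good event.} Summing $e^{|p_i|-k}$ over $B_{4R}$ gives
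$\E(W-k)_+\le CR^de^{-k}$.

Since $V$ is bounded below and has finite range, \eqref{E:gnz} and \eqref{E:ruelle}
give $\rho_2(x_1,x_2)\le Ce^{-\beta V(x_1-x_2)}$. Let $y$ be large. Outside an event
of probability $CR^de^{-\beta y}$, every pair with a member in $B_{4R}$ then has
$|V(q_i-q_j)|\le y$. By \eqref{E:ruelle}, outside an event of probability
$CR^de^{-cy}$, every particle in $B_{4R}$ has at most $\sqrt y$ others within
distance one. Hence $\mu(L>Cy^2)\le CR^de^{-cy}$, and integration gives
$\E M\le CR^de^{-ck}$.

Let $\Omega_R$ be the event that the orbit is a solution and
$\int_0^RM(\Phi_t\omega)\,\ud t\le1$. Then $\mu(\Omega_R^c)\le R^{-40}$ if $C_1$ is
large.

\paragraph{Step II: a weighted comparison.} Let $\omega,\omega'\in\Omega_R$ and put
$M(t)=M(\Phi_t\omega)+M(\Phi_t\omega')$. In either solution, a particle in $B_{2R}$
has speed at most $2k+M(t)$ and satisfies $\sum_j\Lambda(q_i-q_j)\le k^2+M(t)$. If
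$c_0$ is small, each particle travels at most $R/10$ inside $B_{2R}$ during the
time interval \eqref{E:cone}. Call the particles initially in $B_R$ shared. They
stay in $B_{2R}$, and all other particles stay outside $B_{0.9R}$.

For a shared particle with states $(q_i,p_i)$ and $(q_i',p_i')$ in the two
solutions, set
\[
  r_i=\min(|q_i|,|q_i'|),\qquad
  \delta_i=\min\big(1,\ |q_i-q_i'|+k^{-1}|p_i-p_i'|\big),
\]
and let $u=\max\big(e^{-0.8R},\ \max_ie^{-r_i}\delta_i\big)$. These are absolutely
continuous functions of time, and $u(0)=e^{-0.8R}$.

Suppose that $r_i<0.8R$ and $\delta_i<1$. Any particle $j$ that interacts with $i$
in either solution is then shared and has $r_j\le r_i+2$. By \eqref{E:V}, almost
everywhere on this set of times,
\[
  \dot\delta_i\le k\delta_i+\frac1k\sum_{j\ne i}
  \big(\Lambda(q_i-q_j)+\Lambda(q_i'-q_j')\big)(\delta_i+\delta_j)
  \le C\big(k+M(t)\big)e^{r_i}u.
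\]
On $\{\delta_i=1\}$ we have $\dot\delta_i=0$ almost everywhere. Also
$|\dot r_i|\le2k+M(t)$. When $u>e^{-0.8R}$, every maximizing index has $r_i<0.8R$.
It follows that $\dot u\le C(k+M(t))u$ almost everywhere.

Gronwall's inequality now gives $u(t)\le e^{-0.8R+C(kt+2)}\le e^{-0.7R}$ under
\eqref{E:cone}, provided that $c_0$ is small. A particle located in $B_{R/2}$ in
either solution is thus shared and has $\delta_i\le e^{-0.2R}$. The two
configurations are therefore $R$-close.
\end{proof}

\section{Shear mixing for equilibrium states}\label{S:shear}

For real $f,g\in L^2(\mu)$ with mean zero, write
\begin{equation}\label{E:C}
  \calC(t,x)\coloneqq\E[g\,U_t(f\circ\tau_x)].
\end{equation}
A shear with velocity $v$ moves the point of observation from $(t,0)$ to $(t,vt)$.
The next lemma plays the role of \cite[Lemma~4.3]{CJ}. It shows that, on average
over $v$, the sheared covariance is small as soon as the displacement $vt$ is
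large. The velocity $v$ itself may be very small.

\begin{lemma}[Averaged shear mixing]\label{L:shear}
Let $\bar f_r=r^{-d}\int_{[0,r]^d}f\circ\tau_y\,\ud y$, and define $\bar g_r$ in
the same way. Then for all $t$,
\begin{equation}\label{E:shear}
  \Big|r^{-2d}\int_{[0,r]^d}\int_{[0,r]^d}\calC(t,y-y')\,\ud y\,\ud y'\Big|
  \le\Norm{\bar f_r}_2\Norm{\bar g_r}_2.
\end{equation}
If $\mu$ is spatially ergodic, the right side tends to zero as $r\to\infty$. If
$\Cov[f,f\circ\tau_x]$ and $\Cov[g,g\circ\tau_x]$ are integrable, it is
$O(r^{-d})$.
\end{lemma}

\begin{proof}
By \eqref{E:commute}, $\calC(t,y-y')=\E[(g\circ\tau_{y'})\,U_t(f\circ\tau_y)]$. The
average in \eqref{E:shear} is therefore $\E[\bar g_r\,U_t\bar f_r]$, and
Cauchy--Schwarz applies. The second assertion is the mean ergodic theorem. The
third follows from
$\Norm{\bar f_r}_2^2\le r^{-d}\int|\Cov[f,f\circ\tau_x]|\,\ud x$.
\end{proof}

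When the state is isotropic, the rotations do the averaging.

\begin{proof}[Proof of Theorem~\ref{thm:moving}]
By \eqref{E:commute}, space and time translations form a unitary representation of
$\R\times\R^d$. Let $\mathsf E$ be its projection-valued spectral measure. For $f$
of mean zero, put $\sigma_f=\Norm{\mathsf E(\cdot)f}_2^2$, so that
\[
  \E\big[\overline f\;U_t(f\circ\tau_x)\big]
  =\int e^{i(\lambda t+\xi\cdot x)}\,\sigma_f(\ud\lambda,\ud\xi).
\]
Spatial ergodicity gives $\sigma_f(\xi=0)=0$.

Let $N\subset\R$ be a Borel set of Lebesgue measure zero, and let
$S=\{(\lambda,\xi):\lambda+\xi\cdot v\in N\}$. The function
\[
  O\longmapsto\sigma_{f\circ O}(S)=\Norm{\mathsf E(S)(f\circ O)}_2^2
\]
is continuous and nonnegative on $SO(d)$. Since $\Phi_t$ commutes with rotations,
$\sigma_{f\circ O}$ is obtained from $\sigma_f$ by rotating $\xi$. For $\xi\ne0$ and
Haar-distributed $O$, the variable $O\xi\cdot v$ has a density, because $d\ge2$ and
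$v\ne0$. The function above thus has Haar integral zero, and so it vanishes at the
identity.

Hence $\sigma_f(S)=0$, which says that the spectral measure of $f$ for the flow
$(\tau_{tv}\Phi_t)$ does not charge $N$. Mixing follows from the Riemann--Lebesgue
lemma and polarization.
\end{proof}

\section{Temporal decay: small shears over long times}\label{S:decay}

Throughout this section, $f$ and $g$ are smooth observables and
$K\coloneqq2/c_0$.

\subsection{Mixing on the line}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
Subtracting constants, we may assume that $f$ and $g$ have mean zero. Take
$R=Kt\log t$, so that \eqref{E:cone} holds for large $t$. By
Proposition~\ref{P:identity} and \eqref{E:taylor},
\begin{equation}\label{E:line-identity}
  \calC(t,\nu t)=\E[\calE_\nu\,g\,U_tf]+O(R^{-1/2}),\qquad|\nu|\le R^{-1/2}.
\end{equation}

Fix $\varepsilon\in(0,1/2)$ and an integer $m\ge1/\varepsilon$, and put
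$r=t^{1/2-\varepsilon}$. For $|y|\le r$, let $\nu=y/t$. Then
$\nu^2R\le Kt^{-2\varepsilon}\log t$, so \eqref{E:line-identity} applies to
$0,\nu,\dots,m\nu$ when $t$ is large. Together with \eqref{E:differences}, this
gives
\[
  \Big|\sum_{l=0}^m(-1)^l\binom ml\calC(t,ly)\Big|\le C_mt^{-1/2},\qquad|y|\le r.
\]
Take $y$ to be the difference of two independent uniform points of $[0,r]$, and
average. Lemma~\ref{L:shear} bounds the terms with $l\ge1$, and we obtain
\[
  |\calC(t,0)|\le2^m\max_{1\le l\le m}\Norm{\bar f_{lr}}_2\Norm{\bar g_{lr}}_2
  +C_mt^{-1/2}.
\]
By the same lemma, the right side tends to zero, and it is $O(1/r)$ under the
integrability assumption. This proves \eqref{E:rate}. Mixing for general functions
in $L^2(\mu)$ follows by density.
\end{proof}

\subsection{Reduction to a frequency band}

From now on $d=2$. Fix $\lambda\in\R$, and let $\Pi$ be the orthogonal projection
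onto the functions $F$ with $U_tF=e^{i\lambda t}F$ for all $t$. We will show that
\begin{equation}\label{E:kappa}
  \kappa\coloneqq\E[g\,\Pi Df]
\end{equation}
vanishes.

Let $\calL$ be the generator of $U_t$ on $L^2(\mu)$, and put
$\calL^\pm=\calL\mp i\lambda$. If $X,a,b$ belong to its domain and $a,b$ are
bounded, then
\begin{equation}\label{E:leibniz}
  \E[(\calL X)\,a\,b]+\E[X\,(\calL^-a)\,b]+\E[X\,a\,(\calL^+b)]=0.
\end{equation}
This follows by differentiating the constant function $\E[U_tX\,U_ta\,U_tb]$ at
$t=0$. The terms containing $\lambda$ cancel.

For $\eta\in L^1(0,1)$ and $T>0$, define the time averages
\begin{equation}\label{E:averages}
  f[\eta,T]\coloneqq\int_0^1\eta(s)e^{-i\lambda Ts}U_{Ts}f\,\ud s,\qquad
  g[\eta,T]\coloneqq\int_0^1\eta(s)e^{i\lambda Ts}U_{Ts}g\,\ud s.
\end{equation}
Note the opposite phases. Both averages are bounded in $L^\infty$, uniformly in
$T$. In the spectral representations of $-i\calL^+$ and $-i\calL^-$, respectively,
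they act as multiplication by $\hat\eta(T\xi)$, where
$\hat\eta(\xi)=\int_0^1\eta(s)e^{i\xi s}\,\ud s$. In particular, the
Riemann--Lebesgue lemma and dominated convergence give
\begin{equation}\label{E:mean-ergodic}
  \int_0^1\eta(s)e^{-i\lambda Ts}U_{Ts}\,\ud s\longrightarrow
  \Big(\int_0^1\eta\Big)\Pi\qquad\text{strongly as }T\to\infty.
\end{equation}

Choose a real $\psi\in C_c^\infty(0,1)$ with $\int\psi=1$ and
$\int s\psi(s)\,\ud s=0$. Set $\zeta(s)=\int_0^s\psi-1$, so that $\zeta(0)=-1$,
$\zeta(1)=0$ and $\int_0^1\zeta=0$. Integration by parts shows that the averages
below lie in the domain of $\calL$ and satisfy
\begin{equation}\label{E:parts}
\begin{aligned}
  T\calL^+f[\psi,T]&=-f[\psi',T],&\qquad T\calL^+f[\psi',T]&=-f[\psi'',T],\\
  T\calL^-g[\psi,T]&=-g[\psi',T],&\qquad T\calL^-g[\zeta,T]&=g-g[\psi,T].
\end{aligned}
\end{equation}

For large integers $j$, let $T_j=2^j$ and $R_j=Kj2^j$. Then \eqref{E:cone} holds
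with $R=R_j$ for all $t\in[0,T_j]$. Define
\begin{equation}\label{E:Y}
  h_j\coloneqq-f[\psi',T_j],\qquad
  Y_j\coloneqq\big(g[\psi,T_j]-g[\psi,R_j]\big)h_j-g[\zeta,T_j]\,f[\psi'',T_j].
\end{equation}
We have $\Norm{Y_j}_\infty\le C$. In each product in $Y_j$, \emph{both} factors are
concentrated on frequencies $\xi$ with $R_j^{-1}\lesssim|\xi|\lesssim T_j^{-1}$.

\begin{proposition}[Reduction to a frequency band]\label{P:band}
As $j\to\infty$,
\begin{equation}\label{E:band}
  \frac\beta{T_j}\,\E[P_{R_j}Y_j]\longrightarrow\kappa.
\end{equation}
\end{proposition}

\begin{proof}
We drop the index $j$. Multiply \eqref{E:ward} at $t=Ts$ by
$-\psi'(s)e^{-i\lambda Ts}$ and integrate over $s\in[0,1]$. Since
$-\int s\psi'(s)\,\ud s=1$, \eqref{E:mean-ergodic} yields
\begin{equation}\label{E:start}
  \beta\,\E[P\,g\,h]=\kappa T+o(T).
\end{equation}

Put $\bar P=\int_0^1U_sP\,\ud s$. Then $\calL\bar P=U_1P-P$, and
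Lemmas~\ref{L:gaussian} and~\ref{L:momentum} give
\begin{equation}\label{E:Pbar}
  \Norm{\bar P-P}_2\le C,\qquad\Norm{\calL\bar P}_2\le C,\qquad\Norm{\bar P}_2\le CR.
\end{equation}
In view of \eqref{E:start} and the first of these bounds, it suffices to prove that
$\E[\bar P\,g\,h]=\E[\bar PY]+o(T)$. We split
\begin{equation}\label{E:split}
  g=g[\psi,R]+\big(g[\psi,T]-g[\psi,R]\big)+\big(g-g[\psi,T]\big).
\end{equation}
The middle term produces the first product in $Y$.

For the first term, let $b=f[\psi,T]-\Pi f$. By \eqref{E:mean-ergodic}, $b$ is
bounded and $\Norm b_2\to0$. By \eqref{E:parts}, $h=T\calL^+b$ and
$\Norm{\calL^-g[\psi,R]}_\infty\le C/R$. Hence \eqref{E:leibniz} and \eqref{E:Pbar}
give
\[
  \big|\E\big[\bar P\,g[\psi,R]\,h\big]\big|
  \le CT\Big(\Norm{\calL\bar P}_2+R^{-1}\Norm{\bar P}_2\Big)\Norm b_2=o(T).
\]

For the last term in \eqref{E:split}, \eqref{E:parts} and \eqref{E:leibniz} give
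\[
  \E\big[\bar P\,(g-g[\psi,T])\,h\big]
  =-T\,\E\big[(\calL\bar P)\,g[\zeta,T]\,h\big]
  -\E\big[\bar P\,g[\zeta,T]\,f[\psi'',T]\big].
\]
The first term on the right has size at most $CT\Norm h_2$. This is $o(T)$ by
\eqref{E:mean-ergodic}, because $\int\psi'=0$. The second term produces the second
product in $Y$.
\end{proof}

\subsection{Summation over bands}

\begin{lemma}[Square-function bound]\label{L:square}
With the sum taken over all large $j$,
\begin{equation}\label{E:square}
  \sum_j\frac{\Norm{Y_j}_1}{\sqrt{\log j}}<\infty.
\end{equation}
\end{lemma}

\begin{proof}
Set
\[
  a_j=\Norm{g[\psi,T_j]-g[\psi,R_j]}_2^2,\qquad
  b_j=\Norm{h_j}_2^2+\Norm{f[\psi'',T_j]}_2^2+\Norm{g[\zeta,T_j]}_2^2.
\]
Then $\Norm{Y_j}_1\le\sqrt{a_jb_j}+b_j$. By Cauchy--Schwarz, it is enough to show
that $\sum_jb_j$ and $\sum_ja_j/\log j$ are finite.

Each $\eta\in\{\psi',\psi'',\zeta\}$ has integral zero and bounded variation, so
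$|\hat\eta(\xi)|\le C\min(|\xi|,|\xi|^{-1})$. Thus $\sum_j|\hat\eta(2^j\xi)|^2$ is
bounded uniformly in $\xi$. The spectral theorem gives $\sum_jb_j<\infty$.

The multiplier associated with $a_j$ vanishes at $\xi=0$. For $\xi\ne0$ it
satisfies
\[
  |\hat\psi(T_j\xi)-\hat\psi(R_j\xi)|
  \le C\min\big(1,\ R_j|\xi|,\ (T_j|\xi|)^{-1}\big).
\]
We sum its square against the weights $1/\log j$. The indices with $R_j|\xi|\le1$
or $T_j|\xi|\ge1$ contribute two bounded geometric series. If any other indices
remain, let $j_0$ be the smallest. Each of them satisfies
$2^j<|\xi|^{-1}<R_{j_0}$, so there are at most $1+\log_2(Kj_0)$ of them, each with
weight at most $1/\log j_0$. The weighted sum is therefore bounded uniformly in
$\xi$, and the spectral theorem gives $\sum_ja_j/\log j<\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:plane}}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Apply \eqref{E:P-tail} with $M=C\sqrt{\log j}$, where $C$ is so large that
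$e^{-cM^2}\le j^{-2}$. Since $Y_j$ is uniformly bounded and $R_j=KjT_j$, we get
\[
  \frac1{T_j}\big|\E[P_{R_j}Y_j]\big|\le Cj\sqrt{\log j}\,\Norm{Y_j}_1+\frac Cj.
\]
If $\kappa\ne0$, Proposition~\ref{P:band} then implies that
\[
  \frac{\Norm{Y_j}_1}{\sqrt{\log j}}\ge\frac{c\,|\kappa|}{j\log j}
\]
for all large $j$. The series $\sum_j1/(j\log j)$ diverges, which contradicts
Lemma~\ref{L:square}. Hence $\kappa=0$. As $g$ was arbitrary, $\Pi Df=0$ for every
smooth observable $f$.

Now let $U_tF=e^{i\lambda t}F$ for all $t$, so that $\Pi F=F$. Translates of smooth
observables are smooth observables, and therefore
\[
  \frac{\ud}{\ud s}\,\E\big[\overline F\,(f\circ\tau_{s\be})\big]
  =\E\big[\overline F\;\Pi D(f\circ\tau_{s\be})\big]=0.
\]
By density, $F\circ\tau_{-s\be}=F$ for every $s$. The unit vector $\be$ was
arbitrary, so $F$ is translation invariant.

If $\mu$ is spatially ergodic, every eigenfunction is thus constant. The case
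$\lambda=0$ is ergodicity. Moreover, functions of mean zero have spectral measures
without atoms, and Wiener's lemma gives \eqref{E:weak-mixing}.
\end{proof}

\end{document}
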